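\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Vol}{\mathrm{Vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmNN}{Theorem}

\title{Completely saturated packings in dimensions 2, 8 and 24}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 52C15, 52C17. Secondary: 52C25}
\keywords{Circle packings, sphere packings, complete saturation, Delaunay triangulations}

\begin{document}
\begin{abstract}
We show that the hexagonal packing is not the only completely saturated packing of the plane by equal discs. The same holds for the $E_8$ packing and for the Leech packing.
\end{abstract}

\maketitle

\section{Introduction}
A packing of $\R^d$ by equal balls is \emph{completely saturated} if one cannot take out finitely many balls and put back a larger number. This form of local optimality was introduced by G.~Fejes T\'oth, G.~Kuperberg and W.~Kuperberg \cite{FKK}. They proved that such packings exist and have maximal density, and Bowen \cite{Bo} extended the existence theorem to arbitrary bodies. Maximal density alone is a much weaker condition, since it survives the removal of a ball.

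In dimensions $2$, $8$ and $24$ the densest periodic packing is unique. It is given by the hexagonal lattice, the $E_8$ lattice \cite{Vi} and the Leech lattice \cite{CKMRV}, and it is completely saturated. Is it the only completely saturated packing? For discs in the plane the question goes back to \cite{FKK}, and to our knowledge it has remained open in all three dimensions. The closest results point towards uniqueness: the optimal isometry invariant random packing of the plane is unique \cite{BHRS}, and nearly optimal packings in dimensions $8$ and $24$ resemble the lattice in most places \cite{BRR}. These statements do not see a set of density zero, and we show that the answer is negative.

\begin{thmNN}[Main Theorem]
Let $d\in\{2,8,24\}$. There is a completely saturated packing of $\R^d$ by equal balls that is not congruent to the densest lattice packing. In particular it is not periodic.
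\end{thmNN}

Boissy and Geninska \cite{BG1,BG2} studied a similar question, local versus global optimality, for the shortest distance between the singularities of a translation surface. They cut the surface along Delaunay edges and gain area from the pieces that are not equilateral triangles. In the plane we use a similar area comparison, which tolerates small overlaps (Theorem~\ref{th:volume}). We apply it on a flat cone of angle $2\pi/17$, which cannot be tiled by equilateral triangles, and deduce that the best packings of this cone have many defects (Theorem~\ref{th:defects}). The required packing is a limit of such packings seen from a well chosen defect (Theorem~\ref{th:limit}). In dimensions $8$ and $24$, the functions constructed in \cite{Vi,CKMRV} take the place of the Delaunay triangles.

Note that a limit of saturated packings need not be saturated: a hole that is slightly too small may become large enough in the limit. This is why we allow overlaps. The proof uses compactness and gives no explicit description of the packing.

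\section{Background}
\subsection{Packings and lattices}\label{sec:lattices}
Throughout, $d\in\{2,8,24\}$. The letters $C$ and $c$ denote positive constants that depend only on $d$ and may change from line to line. We write $B(z,r)$ for the closed ball of center $z$ and radius $r$, and $B_R=B(0,R)$. We identify a packing with its set of centers, so a \emph{packing} is a subset of $\R^d$ with mutual distances at least $1$.

Let $\Lambda$ be the hexagonal, $E_8$ or Leech lattice, scaled to have minimal distance $1$, and let $\delta$ be its number of points per unit volume. We use three standard facts (see \cite[Chapter~4]{CS}).
\begin{itemize}
\item Squared distances in $\Lambda$ belong to $\frac12\Z$.
\item The group $\Aut(\Lambda)\subset O(d)$ has order $12$, $2^{14}3^55^27$ or $2^{22}3^95^47^2\cdot11\cdot13\cdot23$. So it has no element of order $17$.
\item For $d=8$ and $d=24$, $\Lambda$ contains an isometric copy $\Lambda_0$ of $\frac1{\sqrt2}D_d$, where $D_d$ is the lattice generated by the vectors $\pm e_i\pm e_j$, $i\neq j$. For $d=2$ we put $\Lambda_0=\Lambda$.
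\end{itemize}
Let $G$ be the group of all affine isometries that preserve $\Lambda$.

The following theorem says that the bound of Cohn and Elkies \cite{CE} is sharp.
\begin{theorem}[\cite{Vi}, \cite{CKMRV}]\label{th:magic}
For $d=8$ and $d=24$ there is a radial Schwartz function $f:\R^d\to\R$ such that $f(x)\leq0$ for $|x|\geq1$, $\widehat f\geq0$ everywhere, and $f(0)=\delta\widehat f(0)=1$.
\end{theorem}

\subsection{Rigid frameworks}
A \emph{framework} is a finite set $W$ that affinely spans $\R^d$, together with a set of pairs of points of $W$ called \emph{bars}. A \emph{flex} is a map $u:W\to\R^d$ such that
\begin{equation}\label{eq:flex}
\langle p-q,u(p)-u(q)\rangle=0
\end{equation}
for each bar $\{p,q\}$. The framework is \emph{rigid} if every flex satisfies \eqref{eq:flex} for all pairs. Equivalently, every flex is the restriction of an infinitesimal isometry. The next lemma is well known.

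\begin{lemma}\label{lem:fit}
For every rigid framework $W$ there are $\eta_W,C_W>0$ with the following property. If $y:W\to\R^d$ is within $\eta_W$ of an isometry, then there is an isometry $\theta$ such that
$$\max_{p\in W}|y(p)-\theta(p)|\leq C_W\sum_{\text{bars }\{p,q\}}\big|\,|y(p)-y(q)|-|p-q|\,\big|.$$
\end{lemma}
\begin{proof}
Choose $\theta$ minimizing $\sum_p|y(p)-\theta(p)|^2$. We may assume that $\theta$ is the identity. Then $u(p)=y(p)-p$ is small and orthogonal to the infinitesimal isometries. By rigidity, the linear map sending such a $u$ to the first order changes of the lengths of the bars is injective. The true changes differ from these by $O(\|u\|^2)$, which is absorbed when $\eta_W$ is small.
\end{proof}

\begin{lemma}\label{lem:rigid}
Every finite subset of $\Lambda_0$ is contained in a finite set $W\subset\Lambda_0$ that is rigid when the bars are the pairs at distance $1$.
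\end{lemma}
\begin{proof}
The \emph{star} of $p\in\Lambda_0$ consists of $p$ and the points of $\Lambda_0$ at distance $1$ from $p$. We first show that it is rigid. For $d=2$ it is a hexagon cut into six triangles, and this is clear.

Let $d\geq8$, and consider the star of $0$ in $D_d$. If a subframework is rigid in its affine span, then projecting a flex onto this span shows that \eqref{eq:flex} holds for all pairs of the subframework (compare \cite{CJKT}). Two roots that are not orthogonal lie in a regular hexagon of roots centered at $0$. Up to signed permutations, an orthogonal pair is $\{e_1+e_2,e_3+e_4\}$ or $\{e_1+e_2,e_1-e_2\}$. These pairs lie in the regular octahedra
$$\{e_i+e_j:1\leq i<j\leq4\}\quad\text{and}\quad\{e_1\pm e_j:2\leq j\leq 4\},$$
which are rigid in dimension $3$ by Dehn's theorem on convex simplicial polyhedra. So \eqref{eq:flex} holds for all pairs of the star.

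The stars of two points at distance $1$ meet in a set that affinely spans $\R^d$. Hence the union of the stars of a finite connected subset of the unit distance graph of $\Lambda_0$ is rigid. This graph is connected, and the lemma follows.
\end{proof}

\section{Packings with overlaps}
In this section we bound the number of points of a packing in which small overlaps are allowed.

Let $0<\kappa\leq1/10$. A \emph{configuration} is a finite set $X\subset\R^d$ with mutual distances at least $1-\kappa$. A \emph{bond} is a pair of points at distance at most $1+\kappa$. Writing $\ell$ for the length of a bond and $x^+=\max(x,0)$, we define the \emph{overlap} and the \emph{strain} of $X$ by
$$h(X)=\sum_{\text{bonds}}(1-\ell)^+,\qquad s(X)=\sum_{\text{bonds}}|\ell-1|.$$

\begin{theorem}\label{th:volume}
If $\kappa$ is small enough, there are $a,A>0$ such that for all $R\geq1$ and all configurations $X\subset B_R$,
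$$\#X+a\,s(X)\leq\delta\,\Vol(B_R)+A\,h(X)+CR^{d-1}.$$
\end{theorem}

We fix such $\kappa$, $a$ and $A$ for the rest of the paper. The planar case rests on a lemma about triangles, which is proved after the theorem.

\begin{lemma}\label{lem:triangle}
Let $\kappa$ be small enough. If a triangle $T$ has sides at least $1-\kappa$ and circumradius at most $1$, then
$$\frac4{\sqrt3}\Area(T)\geq1+\frac12\sum|\ell-1|-\frac52\sum(1-\ell)^+,$$
where both sums run over the sides of length $\ell\leq1+\kappa$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:volume}]
{\bf Case 1: $d=2$.} As in the proof of Thue's theorem in \cite{CW}, we add points to $X$, each at distance at least $1$ from all the others, until no point of the plane can be added. Take a Delaunay triangulation of the resulting set. Its circumradii are at most $1$.

Since $(1+\kappa)^2<2(1-\kappa)^2$, the closed disc having a bond of $X$ as a diameter contains no third point. So each bond of $X$ is a side of two triangles. Conversely, each side shorter than $1$ is a bond of $X$.

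The triangles with a vertex in $X$ lie in $B_{R+2}$, and counting angles shows that there are at least $2\#X$ of them. Summing Lemma~\ref{lem:triangle} over these triangles gives
$$\frac4{\sqrt3}\Area(B_{R+2})\geq2\#X+s(X)-5h(X).$$
This is the required inequality, since $\delta=2/\sqrt3$.

\medskip
{\bf Case 2: $d=8$ or $24$.} Let $f$ be as in Theorem~\ref{th:magic}, viewed also as a function of the radius. Let $k$ be the number of unit vectors of $\Lambda$. For $\ell$ close to $1$, Poisson summation gives
$$1+kf(\ell)\geq\sum_{p\in\Lambda}f(\ell p)=\delta\ell^{-d}\sum_{q\in\Lambda^*}\widehat f(q/\ell)\geq\ell^{-d}.$$
As $f(1)\leq0$, equality holds at $\ell=1$. Hence $f(1)=0$ and $f'(1)=-d/k<0$, as was observed in \cite{CM}. So for small $\kappa$ there are $a,A>0$ such that
$$2f(\ell)\leq-a|\ell-1|+A(1-\ell)^+\qquad\text{for }|\ell-1|\leq\kappa.$$
Pairs that are not bonds have $f\leq0$, and therefore
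\begin{equation}\label{eq:upper}
\sum_{x,y\in X}f(x-y)\leq\#X-a\,s(X)+A\,h(X).
\end{equation}

For $x\in B_R$ put $F(x)=\delta\int_{B_R}f(x-y)\,dy$. The decay of $f$ gives $|F(x)-1|\leq C(1+R-|x|)^{-2}$. We apply the positive definiteness of $f$ to the counting measure of $X$ minus $\delta$ times the Lebesgue measure of $B_R$:
\begin{align*}
\sum_{x,y\in X}f(x-y)&\geq2\sum_{x\in X}F(x)-\delta\int_{B_R}F\\
&\geq2\#X-\delta\,\Vol(B_R)-CR^{d-1}.
\end{align*}
Here we used that a spherical shell of thickness $1$ in $B_R$ contains at most $CR^{d-1}$ points of $X$. Together with \eqref{eq:upper}, this proves the theorem.
\end{proof}

A planar analogue of Theorem~\ref{th:magic} was recently obtained with interval arithmetic \cite{OA}. We do not need it.

\begin{proof}[Proof of Lemma~\ref{lem:triangle}]
Let $\ell_1\geq\ell_2\geq\ell_3$ be the sides and put $Q=\frac4{\sqrt3}\Area(T)$. The claim can be rewritten as
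$$Q\geq1+\frac12\sum(\ell-1)^+-2\sum(1-\ell)^+.$$
At $(1,1,1)$ the function $Q$ equals $1$ and its partial derivatives equal $2/3$. We choose $\kappa$ so that they stay in $[\frac12,1]$ on $[1-\kappa,1+\kappa]^3$. This settles the case $\ell_1\leq1+\kappa$.

Assume now that $\ell_1>1+\kappa$, so that $\ell_1$ does not occur in the sums. Put $b=\min(1,\ell_3)$. By the law of sines, all angles are at least $\beta=\arcsin(b/2)\leq\pi/6$. The largest angle thus lies in $[\pi/3,\pi-2\beta]$, and its sine is at least $\sin2\beta\geq b\sqrt3/2$. Hence $Q\geq b\ell_2\ell_3$. If $\ell_3\geq1$, this is at least $1+(\ell_2-1)+(\ell_3-1)$. If $\ell_3<1$, then $\frac12\leq\ell_3^2\leq1$ and
$$Q\geq\ell_3^2+(\ell_2-1)\ell_3^2\geq1-2(1-\ell_3)+\tfrac12(\ell_2-1)^+-(1-\ell_2)^+.$$
In both cases the claim follows.
\end{proof}

\section{Symmetric configurations}
In this section we show that a symmetry of order $17$ forces many defects.

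We identify $\R^d$ with $\mathbb{C}^{d/2}$ and let $g$ be the multiplication by $e^{2\pi i/17}$. Fix a basis of $\Lambda$ and a basis of $\Lambda_0$. An \emph{affine basis} of either lattice will mean a set $\{p,p+b_1,\dots,p+b_d\}$, where $p$ is a point of that lattice and $(b_i)$ is its fixed basis. We choose, once and for all:
\begin{itemize}
\item a number $r\geq2d$ such that each ball of radius $r$ contains an affine basis of $\Lambda$ and one of $\Lambda_0$;
\item a rigid set $W\subset\Lambda_0$ containing $\Lambda_0\cap B_{4r}$, given by Lemma~\ref{lem:rigid};
\item a number $\rho\geq10r$ such that $W\subset B_{\rho-4r}$.
\end{itemize}

An isometry $\psi$ of $\R^d$ is an \emph{$\varepsilon$-chart} of $X$ at $z\in\R^d$ if each point of $\psi(X)\cap B(\psi(z),\rho)$ is at distance less than $\varepsilon$ from $\Lambda$, and each point of $\Lambda\cap B(\psi(z),\rho)$ is at distance less than $\varepsilon$ from $\psi(X)$. If there is no such chart, we call $z$ an \emph{$\varepsilon$-defect} of $X$. We put
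$$\Omega_R=\{z\in\R^d:R/4\leq|z|\leq3R/4\}.$$

\begin{theorem}\label{th:defects}
For every $M>0$ there are $\varepsilon,\nu>0$ such that the following holds for all large $R$. If $X$ is a $g$-invariant configuration with $s(X)\leq MR^{d-1}$, then $\Omega_R$ contains at least $\nu R^{d-1}$ points, at mutual distances at least $1$, that are $\varepsilon$-defects of $X$.
\end{theorem}

For $x\neq0$ and a positive integer $t$, let $T(x,t)$ be the \emph{tube} of points within distance $4dt$ of the segment $[x,gx]$. If this tube has no defect, the orientation of the lattice must turn gradually along it. The next lemma says that the resulting strain is much larger than the cross-section $t^{d-1}$. It is an elementary discrete relative of the rigidity estimate of \cite{FJM}, and we prove it at the end of the section.

\begin{lemma}\label{lem:tube}
Let $t$ be a large enough integer and let $\varepsilon=t^{-2}$. If $X$ is a $g$-invariant configuration with no $\varepsilon$-defect in $T(x,t)$, then
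$$s\big(X\cap T(x,t)\big)\geq c\,t^d.$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:defects}]
Let $H$ be the $(d-1)$-dimensional ball of points $x\in\mathbb{C}^{d/2}$ that have a real first coordinate and lie within $R/10$ of $(R/2,0,\dots,0)$. The points of $[x,gx]$ have the form $\zeta x$, where $\zeta$ lies on the chord $[1,e^{2\pi i/17}]$.

Let $x,x'\in H$ and $\Delta=|\zeta x-\zeta'x'|$. The first coordinates of $\zeta x$ and $\zeta'x'$ have modulus at least $R/3$, and their arguments are those of $\zeta$ and $\zeta'$. Hence $|\zeta-\zeta'|\leq C\Delta/R$, and then $|x-x'|\leq C\Delta$. So, when $R$ is large compared to $t$, we can find at least $c(R/t)^{d-1}$ points $x\in H$ whose tubes $T(x,t)$ lie in $\Omega_R$ and are at mutual distances at least $1$.

Put $\varepsilon=t^{-2}$. By Lemma~\ref{lem:tube}, at most $CMR^{d-1}t^{-d}$ of these tubes are free of $\varepsilon$-defects. We fix $t$, depending on $M$, so that this is less than half of them, and we pick one defect in each of the other tubes.
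\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tube}]
The constants below do not depend on $t$, $x$ or $X$. We denote by $D\psi$ the linear part of an isometry $\psi$, and we put
$$\|\psi-\psi'\|_z=|\psi(z)-\psi'(z)|+\|D\psi-D\psi'\|.$$
Moving $z$ by a bounded distance changes this quantity by a bounded factor.

\medskip
{\bf Step 1: changes of charts.} Let $\psi$ and $\psi'$ be $\varepsilon$-charts at $z$ and $z'$, with $|z-z'|\leq r$. We claim that
\begin{equation}\label{eq:change}
\|\psi-\gamma\psi'\|_z\leq C\varepsilon\quad\text{for some }\gamma\in G.
\end{equation}
Take an affine basis $(p_i)$ of $\Lambda$ in $B(\psi'(z'),r)$. There are $x_i\in X$ and $q_i\in\Lambda$ with $|\psi'(x_i)-p_i|<\varepsilon$ and $|\psi(x_i)-q_i|<\varepsilon$. The distances $|p_i-p_j|$ and $|q_i-q_j|$ are bounded, differ by less than $4\varepsilon$, and have squares in $\frac12\Z$. So they are equal. The isometry $\gamma$ with $\gamma(p_i)=q_i$ maps $\Lambda$ into $\Lambda$, hence onto $\Lambda$ because it preserves volume. Finally $\psi$ and $\gamma\psi'$ differ by less than $2\varepsilon$ at the points $x_i$, which gives \eqref{eq:change}.

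Let $(e_i)$ be an orthonormal basis with $gx-x=Le_1$, $L>0$. Consider the grid
$$\mathcal{Z}=\Big\{x+\sum n_ie_i:\ n\in\Z^d,\ 0\leq n_1\leq L+2t,\ 0\leq n_i\leq2t\text{ for }i\geq2\Big\}.$$
For $t\geq\rho$, the balls $B(z,\rho)$ with $z\in\mathcal{Z}$ lie in the tube. Choose a chart $\psi_z$ at each $z\in\mathcal{Z}$.

An element of $G$ that is within $C\varepsilon$ of the identity for some $\|\cdot\|_z$ fixes an affine basis, so it is the identity. Hence \eqref{eq:change} attaches a unique element of $G$ to each oriented edge of the grid, and the product around each unit square is trivial. The grid is a box, so its cycles are generated by these squares. After composing each $\psi_z$ with an element of $G$, we may therefore assume that
\begin{equation}\label{eq:rough}
\|\psi_z-\psi_{z'}\|_z\leq C\varepsilon
\end{equation}
whenever $z$ and $z'$ are \emph{neighbors}, that is, vertices of one unit cube of the grid.

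\medskip
{\bf Step 2: better charts.} For $z\in\mathcal{Z}$ choose $p_z\in\Lambda_0$ within $r$ of $\psi_z(z)$. For $p\in p_z+W$, let $x_z(p)$ be the unique point of $X$ with $|\psi_z(x_z(p))-p|<\varepsilon$. The map $x_z$ sends the bars of $p_z+W$ to bonds contained in $B(z,\rho)$. Let $\sigma_z$ be the sum of $|\ell-1|$ over these bonds. Then
\begin{equation}\label{eq:sigma}
\sigma_z\leq C\varepsilon,\qquad\sum_{z\in\mathcal{Z}}\sigma_z\leq C\,s\big(X\cap T(x,t)\big).
\end{equation}
By Lemma~\ref{lem:fit} there is an isometry $\varphi_z$ such that $|\varphi_z(x_z(p))-p|\leq C\sigma_z$ for all $p\in p_z+W$. In particular $\|\varphi_z-\psi_z\|_z\leq C\varepsilon$.

Let $z$ and $z'$ be neighbors. An affine basis of $\Lambda_0$ in $B(\psi_z(z),r)$ is contained in both $p_z+W$ and $p_{z'}+W$. On this basis the maps $x_z$ and $x_{z'}$ differ by at most $C\varepsilon$, by \eqref{eq:rough}, so they coincide there. It follows that
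\begin{equation}\label{eq:fine}
\|\varphi_z-\varphi_{z'}\|_z\leq C(\sigma_z+\sigma_{z'}).
\end{equation}

\medskip
{\bf Step 3: long segments.} Put $y(z)=\varphi_z(z)$. Consider grid points $z_i=z_0+iw$ for $0\leq i\leq t$, where $w\neq0$ has coordinates in $\{-1,0,1\}$. Let $S=\sum_i\sigma_{z_i}$, so that $S\leq Ct\varepsilon$. We claim that
\begin{equation}\label{eq:segment}
\big|\,|y(z_t)-y(z_0)|-t|w|\,\big|\leq CS.
\end{equation}
By \eqref{eq:fine}, the vector $y(z_t)-y(z_0)$ is within $CS$ of $v=\sum_{i<t}v_i$, where $v_i=D\varphi_{z_i}w$. Clearly $|v|\leq t|w|$. By \eqref{eq:fine} again, $|v_i-v_0|\leq CS$, and so
$$\langle v_i,v_0\rangle=|w|^2-\tfrac12|v_i-v_0|^2\geq|w|^2-CS^2.$$
Hence $|v|\geq t|w|-CtS^2$. Since $tS\leq Ct^2\varepsilon=C$, we get \eqref{eq:segment}.

\medskip
{\bf Step 4: a chain of large cubes.} We use coordinates in the basis $(e_i)$. Given $o\in\{0,\dots,t-1\}^d$, consider the subsets
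$$V_j=x+o+jte_1+t\{0,1\}^d,\qquad0\leq j\leq J=\lfloor L/t\rfloor,$$
of $\mathcal{Z}$. Any two points of $V_j$ are the ends of a segment as in Step~3. Let $S_j$ be the sum of the corresponding quantities $S$. Then $S_j\leq Ct\varepsilon$.

Let $z\in V_j$. By \eqref{eq:sigma} and \eqref{eq:fine}, the maps $y$ and $\varphi_z$ differ by at most $Ct^2\varepsilon=C$ on $V_j$. After scaling by $1/t$, we can thus apply Lemma~\ref{lem:fit} to the vertices of the unit cube, with all pairs as bars. With \eqref{eq:segment}, this gives an isometry $\theta_j$ such that $|y-\theta_j|\leq CS_j$ on $V_j$. In particular
\begin{equation}\label{eq:close}
\|D\theta_j-D\varphi_z\|\leq C/t\quad\text{for }z\in V_j.
\end{equation}

The sets $V_j$ and $V_{j+1}$ share the vertices of a facet. So the images of $e_2,\dots,e_d$ under $D\theta_j$ and $D\theta_{j+1}$ differ by at most $C(S_j+S_{j+1})/t$. By \eqref{eq:close} these two orthogonal maps have the same determinant, so the images of $e_1$ satisfy a bound of the same form. Summing over $j$, we obtain
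$$\|D\theta_0-D\theta_J\|\leq\frac Ct\sum_jS_j.$$

We now choose $o$. A given $\sigma_z$ occurs a bounded number of times in $\sum_jS_j$, and only if $z\equiv x+o+iw$ modulo $t$ for some $i$ and $w$ as in Step~3. This holds for at most $Ct$ of the $t^d$ values of $o$. So for some $o$ we have $\sum_jS_j\leq Ct^{1-d}\sum_z\sigma_z$.

Let $z^*$ be a grid point within distance $1$ of $gx$. The points $x$ and $z^*$ are within $Ct$ steps of $V_0$ and $V_J$ respectively, and each step changes $D\psi_z$ by at most $C\varepsilon$. Using \eqref{eq:sigma} and \eqref{eq:close}, we conclude that
\begin{equation}\label{eq:turn}
\|D\psi_x-D\psi_{z^*}\|\leq\frac Ct+\frac C{t^d}\,s\big(X\cap T(x,t)\big).
\end{equation}

\medskip
{\bf Step 5: the symmetry.} Since $gX=X$, the isometry $\psi_xg^{-1}$ is an $\varepsilon$-chart at $gx$. By \eqref{eq:change} there is $U\in\Aut(\Lambda)$ with $\|D\psi_x\,g^{-1}-UD\psi_{z^*}\|\leq C\varepsilon$. Hence
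$$\|D\psi_x\,g^{-1}(D\psi_x)^{-1}-U\|\leq\|D\psi_x-D\psi_{z^*}\|+C\varepsilon.$$
The conjugacy class of $g^{-1}$ in $O(d)$ is compact and consists of elements of order $17$. It is therefore at positive distance from the finite group $\Aut(\Lambda)$, and the left side is at least $c$. For large $t$, the lemma now follows from \eqref{eq:turn}.
\end{proof}

\section{Completely saturated packings}
In this section we finish the proof of the Main Theorem. Its last assertion follows from the first, because a completely saturated packing has maximal density and the densest periodic packing is unique. So it remains to prove the following.

\begin{theorem}\label{th:limit}
There is a completely saturated packing $P\subset\R^d$ that is not congruent to $\Lambda$.
\end{theorem}

The existence proofs in \cite{FKK,Bo} use the fact that a nearly optimal packing can be improved in only a small proportion of space. We follow this scheme, but we need a small proportion of the defects, and these fill a negligible part of space. To get it we put a price $K$ on overlaps and use monotonicity in $K$.

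Let $\mathcal{X}_R$ be the set of $g$-invariant configurations in $B_R$. For an integer $K\geq A+1$, put
$$E_K(X)=\delta\,\Vol(B_R)-\#X+K\,h(X),\qquad m(K,R)=\min_{X\in\mathcal{X}_R}E_K(X).$$
The minimum exists by compactness, and it is nondecreasing in $K$. We say that a configuration $X$ is \emph{$(K,j)$-improvable at $z$} if there is a configuration $X'$ that agrees with $X$ outside $B(z,j)$ and satisfies
$$\#X'-K\,h(X')\geq\#X-K\,h(X)+\tfrac12.$$
No symmetry is required of $X'$.

\begin{lemma}\label{lem:improve}
Let $K'\geq K\geq A+1$, $j\geq1$ and $R\geq50(j+1)$. Let $X\in\mathcal{X}_R$ minimize $E_{K'}$, and let $Z\subset\Omega_R$ have mutual distances at least $1$. Then $X$ is $(K,j)$-improvable at no more than
$$C_0\,j^d\big(m(K',R)-m(K,R)\big)$$
points of $Z$, where $C_0$ depends only on $d$.
\end{lemma}
\begin{proof}
For $z\in\Omega_R$, the $17$ points $g^kz$ are at mutual distances at least $2\sin(\pi/17)R/4>2j+2$. Among the points of $Z$ at which $X$ is improvable, choose a maximal family $z_1,\dots,z_n$ such that all the $17n$ points $g^kz_i$ are at mutual distances greater than $2j+2$. By maximality, each point of $Z$ at which $X$ is improvable is within $2j+2$ of some $g^kz_i$. So there are at most $Cj^dn$ such points.

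We carry out an improvement in each ball $B(z_i,j)$, and the rotated improvement in each $B(g^kz_i,j)$. These balls lie in $B_R$ and are more than $2$ apart. The result is therefore a configuration $X''\in\mathcal{X}_R$, and the gains add up:
$$m(K,R)\leq E_K(X'')\leq E_K(X)-\frac{17n}2\leq m(K',R)-\frac{17n}2.$$
This bounds $n$ as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:limit}]
We first bound $m(K,R)$. Consider the open wedge of points whose first complex coordinate has argument in $(-\pi/17,\pi/17)$. Take the points of $\Lambda\cap B_R$ that lie in this wedge at distance at least $1/2$ from its boundary, together with their images under the powers of $g$. They form a packing in $\mathcal{X}_R$ with at least $\delta\Vol(B_R)-CR^{d-1}$ points. Hence $m(K,R)\leq CR^{d-1}$, with $C$ independent of $K$.

Theorem~\ref{th:volume} now shows that $m(K,R)\geq-CR^{d-1}$, and that every minimizer $X$ of $E_K$ satisfies
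\begin{equation}\label{eq:apriori}
a\,s(X)+(K-A)\,h(X)\leq CR^{d-1}.
\end{equation}
So Theorem~\ref{th:defects} applies to all minimizers, with the same constants $\varepsilon$ and $\nu$.

By a diagonal argument there is a sequence $R_n\to\infty$ such that
$$m(K)=\lim_{n\to\infty}\frac{m(K,R_n)}{R_n^{d-1}}$$
exists for every integer $K\geq A+1$. The sequence $m(K)$ is nondecreasing and bounded, so it has a limit $m_\infty$. For each integer $j\geq1$ we fix $K_j$ such that
\begin{equation}\label{eq:Kj}
C_0\,j^d\big(m_\infty-m(K_j)\big)<2^{-j-1}\nu.
\end{equation}

\medskip
{\bf Claim:} For every integer $k\geq1$ there is a configuration $Y_k$ such that:
\begin{enumerate}
\item the origin is an $\varepsilon$-defect of $Y_k$;
\item the points of $Y_k\cap B_k$ are at mutual distances at least $1-1/k$;
\item for each $j\leq k$, $Y_k$ is not $(K_j,j)$-improvable at the origin.
\end{enumerate}

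Take $K'\geq\max(K_1,\dots,K_k)$ large, and then $R=R_n$ with $n$ large. Let $X\in\mathcal{X}_R$ minimize $E_{K'}$, and let $Z$ be the set of at least $\nu R^{d-1}$ defects given by Theorem~\ref{th:defects}.

At most $k\,h(X)$ pairs of $X$ are at distance less than $1-1/k$. By \eqref{eq:apriori}, the number of $z\in Z$ such that $B(z,k)$ contains such a pair is at most $Ck^{d+1}R^{d-1}/(K'-A)$. We choose $K'$ so that this is less than $\nu R^{d-1}/2$.

Since $m(K')\leq m_\infty$, Lemma~\ref{lem:improve} and \eqref{eq:Kj} show that for large $n$ and each $j\leq k$, $X$ is $(K_j,j)$-improvable at fewer than $2^{-j-1}\nu R^{d-1}$ points of $Z$. Altogether we have excluded fewer than $\nu R^{d-1}$ points. If $z\in Z$ is not excluded, then $Y_k=X-z$ has the three properties. This proves the claim.

\medskip
The sets $Y_k$ have mutual distances at least $1-\kappa$, so a subsequence converges locally to a set $P$. From now on $k$ runs through this subsequence. By the second property, $P$ is a packing. If an isometry mapped $P$ onto $\Lambda$, it would be an $\varepsilon$-chart of $Y_k$ at the origin for large $k$, contrary to the first property. So $P$ is not congruent to $\Lambda$.

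Suppose that $P$ is not completely saturated. Then there are finite sets $F\subset P$ and $F'$, with $F'$ disjoint from $P\setminus F$ and $\#F'=\#F+1$, such that $(P\setminus F)\cup F'$ is a packing. Fix $j$ with $F\cup F'\subset B_{j-1}$. For large $k$, let $F_k\subset Y_k$ be the set of $\#F$ points that converge to those of $F$, and put
$$Y_k'=(Y_k\setminus F_k)\cup F'.$$
The distance between $F'$ and $Y_k\setminus F_k$ is at least $1-o(1)$, and only boundedly many bonds of $Y_k'$ meet $F'$. So for large $k$, $Y_k'$ is a configuration that agrees with $Y_k$ outside $B_j$, and
$$\#Y_k'=\#Y_k+1,\qquad h(Y_k')\leq h(Y_k)+o(1).$$
The number $K_j$ does not depend on $k$. Hence $Y_k$ is $(K_j,j)$-improvable at the origin for large $k$, contrary to the third property. Therefore $P$ is completely saturated.
\end{proof}

\begin{thebibliography}{CKMRV}

\bibitem[BG1]{BG1} C.~Boissy, S.~Geninska, \emph{Systoles in translation surfaces}, arXiv:1707.05060.

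\bibitem[BG2]{BG2} C.~Boissy, S.~Geninska, \emph{Relative systoles in hyperelliptic translation surfaces}, arXiv preprint, 2020.

\bibitem[BRR]{BRR} K.~J.~B\"or\"oczky, D.~Radchenko, J.~P.~G.~Ramos, \emph{A quantitative stability result for the sphere packing problem in dimensions 8 and 24}, J. Reine Angew. Math. 808 (2024).

\bibitem[Bo]{Bo} L.~Bowen, \emph{On the existence of completely saturated packings and completely reduced coverings}, Geom. Dedicata 98 (2003).

\bibitem[BHRS]{BHRS} L.~Bowen, C.~Holton, C.~Radin, L.~Sadun, \emph{Uniqueness and symmetry in problems of optimally dense packings}, Math. Phys. Electron. J. 11 (2005).

\bibitem[CW]{CW} H.-C.~Chang, L.-C.~Wang, \emph{A simple proof of Thue's theorem on circle packing}, arXiv:1009.4322.

\bibitem[CE]{CE} H.~Cohn, N.~Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. 157 (2003).

\bibitem[CJKT]{CJKT} H.~Cohn, Y.~Jiao, A.~Kumar, S.~Torquato, \emph{Rigidity of spherical codes}, Geom. Topol. 15 (2011).

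\bibitem[CKMRV]{CKMRV} H.~Cohn, A.~Kumar, S.~D.~Miller, D.~Radchenko, M.~Viazovska, \emph{The sphere packing problem in dimension 24}, Ann. of Math. 185 (2017).

\bibitem[CM]{CM} H.~Cohn, S.~D.~Miller, \emph{Some properties of optimal functions for sphere packing in dimensions 8 and 24}, arXiv:1603.04759.

\bibitem[CS]{CS} J.~H.~Conway, N.~J.~A.~Sloane, \emph{Sphere packings, lattices and groups}, third edition, Springer, 1999.

\bibitem[FKK]{FKK} G.~Fejes T\'oth, G.~Kuperberg, W.~Kuperberg, \emph{Highly saturated packings and reduced coverings}, Monatsh. Math. 125 (1998).

\bibitem[FJM]{FJM} G.~Friesecke, R.~D.~James, S.~M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. 55 (2002).

\bibitem[OA]{OA} OpenAI, \emph{A sharp Fourier certificate for planar circle packing}, preprint, 2026, github.com/openai/math.

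\bibitem[Vi]{Vi} M.~Viazovska, \emph{The sphere packing problem in dimension 8}, Ann. of Math. 185 (2017).

\end{thebibliography}

\end{document}
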